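\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Min}{Min}

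\begin{document}

\title[Totally geodesic symmetric subspaces]{Totally geodesic symmetric subspaces in\\ manifolds of non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed real analytic Riemannian manifold of non-positive curvature, and let $\Sigma$ be a symmetric space of non-compact type without factors of rank one. We prove that, up to parallel displacement, all totally geodesic copies of $\Sigma$ in $M$ lie in finitely many closed totally geodesic locally symmetric submanifolds. The copies are not assumed to be closed, maximal or of small codimension. As consequences, the fundamental group of $M$ determines which irreducible symmetric spaces of higher rank occur totally geodesically in $M$, and a single dense copy forces $M$ to be locally symmetric.
\end{abstract}

\maketitle

\section{Introduction}

A submanifold of a Riemannian manifold is totally geodesic if its second fundamental form vanishes. In a symmetric space such submanifolds are governed by algebra. They correspond to Lie triple systems and, in the non-compact case, the theorem of Karpelevich and Mostow~\cite{Ka,Mo} produces one from every semisimple group of isometries. They were classified in rank one by Wolf~\cite{Wo} and in rank two by Chen, Nagano and Klein~\cite{CN,Kl}. Berndt and Olmos~\cite{BO} completed the determination of their least codimension, and Kollross and Rodr\'iguez-V\'azquez~\cite{KR} found the maximal ones in all exceptional spaces. At the other extreme, a generic metric in dimension at least four has no proper totally geodesic submanifolds other than geodesics~\cite{MW}.

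In this article we show that the algebraic theory reaches well beyond symmetric ambient spaces. In a closed analytic manifold of non-positive curvature, it accounts for every totally geodesic submanifold that is itself symmetric of higher rank.

By a \emph{higher rank space} we mean a symmetric space of non-compact type all of whose irreducible factors have rank at least two. Two complete totally geodesic submanifolds of a Hadamard manifold are \emph{parallel} if they are at finite Hausdorff distance.

\begin{maintheorem}\label{th:A}
Let $M$ be a closed real analytic Riemannian manifold of non-positive sectional curvature and let $\Sigma$ be a higher rank space. Then $M$ contains finitely many closed, immersed, totally geodesic, locally symmetric submanifolds $M_1,\dots,M_k$ with the following property. Every totally geodesic submanifold of the universal cover of $M$ which is isometric to $\Sigma$ is parallel to a totally geodesic submanifold of a lift of some $M_i$.
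\end{maintheorem}

The first consequence is a closing theorem: a local condition on the metric turns out to be a property of the fundamental group.

\begin{maintheorem}\label{th:B}
Let $M$ be as in Theorem~\ref{th:A} and let $\Sigma$ be an irreducible higher rank space with isometry algebra $\g g$. The following are equivalent:
\begin{enumerate}[i)]
\item $M$ contains a totally geodesic submanifold, not necessarily complete, which is locally homothetic to $\Sigma$.
\item $M$ contains a closed, immersed, totally geodesic, locally symmetric submanifold whose universal cover contains a totally geodesic submanifold homothetic to $\Sigma$.
\item $\pi_1(M)$ contains a cocompact lattice of a connected semisimple Lie group, with trivial centre and no compact factors, whose Lie algebra contains $\g g$.
\end{enumerate}
\end{maintheorem}

The second consequence is a form of rank rigidity in which the hypothesis concerns one submanifold, and not every geodesic as in the theorem of Ballmann~\cite{Ba} and Burns and Spatzier~\cite{BSp}.

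\begin{maincorollary}\label{cor:C}
Let $M$ be as in Theorem~\ref{th:A}. If some totally geodesic immersion of a higher rank space into $M$ has dense image, then $M$ is locally symmetric.
\end{maincorollary}

Finally, Theorem~\ref{th:A} turns classification results in symmetric spaces into statements about arbitrary metrics. For irreducible $\Sigma$, let $m(\Sigma)$ be the least dimension of an irreducible symmetric space of non-compact type with a proper totally geodesic submanifold homothetic to $\Sigma$.

\begin{maincorollary}\label{cor:D}
Let $M$ be as in Theorem~\ref{th:A} and let $\Sigma$ be an irreducible higher rank space. If $\dim M<\min\{m(\Sigma),2\dim\Sigma\}$, then the totally geodesic copies of $\Sigma$ in the universal cover form finitely many parallel classes modulo $\pi_1(M)$, and each class sweeps out a closed submanifold of $M$.

For $\Sigma=\mathsf F_4^4/\mathsf{Sp}_3\mathsf{Sp}_1$ this applies whenever $\dim M<40$. If $\dim M=40$ and there are infinitely many classes, then $M$ is locally homothetic to $\mathsf E_6^2/\mathsf{SU}_6\mathsf{Sp}_1$.
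\end{maincorollary}

The closest earlier results are the following. Bangert and Schroeder~\cite{BS} proved that $M$ contains a closed $k$-flat as soon as its universal cover contains a $k$-flat. In the situation of Theorem~\ref{th:B} this gives a free abelian subgroup of $\pi_1(M)$, whereas we obtain a lattice of higher rank. In dimension four, Schroeder~\cite{Sc} proved closedness and finiteness for the maximal submanifolds of higher geometric rank. Filip, Fisher and Lowe~\cite{FFL} showed that a closed analytic manifold of negative curvature and dimension at least three with infinitely many closed totally geodesic hypersurfaces is hyperbolic. Under a restriction on the dimension, they reached the same conclusion from one non-closed complete hypersurface. When $M$ is locally symmetric, the closures of totally geodesic submanifolds are described by Ratner's theorem~\cite{Ra}. To our knowledge, neither the finiteness in Theorem~\ref{th:A} nor the existence of even one closed submanifold $M_i$ was known for general $M$.

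We use analyticity in an essential way, and we do not know whether Theorem~\ref{th:A} holds for smooth metrics. Subspaces with flat factors or factors of rank one are not treated.

As in \cite{BS,FFL}, the proof starts from the fact that the totally geodesic immersions $\Sigma\to M$ form a compact analytic set. The group $G$ of $\Sigma$ acts on this set, but no invariant measure is given. We construct one from two new geometric facts. The first is that proper convex subsets of $\Sigma$ are exponentially thin (Lemma~\ref{lem:thin}). This is a quantitative relative of the rigidity of convex sets due to Kleiner and Leeb~\cite{KL} and Quint~\cite{Qu}, and it replaces the Margulis function in a non-escape argument of the type used in~\cite{EM}. The second is that non-positive curvature forces a sign on the sum of the Lyapunov exponents (Proposition~\ref{prop:exp}). The idea of deriving invariance from Lyapunov exponents comes from \cite{NZ,BRW}. Cocycle superrigidity and Cartan's method of equivalence then produce a homogeneous family of immersions, in the spirit of~\cite{GoS}, and geometric superrigidity~\cite{MSY} turns this family into a symmetric subspace.

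The paper is organized as follows. Section~\ref{sec:pre} collects preliminaries on convexity, on the space of immersions and on harmonic maps. Section~\ref{sec:thin} deals with convex sets and non-escape, and Section~\ref{sec:exp} with invariant measures. In Section~\ref{sec:hom} we construct homogeneous families, and in Section~\ref{sec:sym} we show that they lie along symmetric subspaces. The main results are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

Throughout, $M=\Gamma\backslash Y$ is as in Theorem~\ref{th:A}, with universal cover $Y$, and $\Sigma=G/K$ is a higher rank space with base point $o$. We take for $G$ the group of real points of the algebraically simply connected group. It is a product of connected simple groups with finite centre, it has property~(T), and every finite-dimensional representation of $\g g$ integrates to $G$.

Let $\g g=\g k\oplus\g p$ be the Cartan decomposition, $\g a\subset\g p$ a maximal abelian subspace, $\g a^+$ a closed Weyl chamber and $A=\exp\g a$. We put $N=\exp\big(\bigoplus_{\gamma>0}\g g_{-\gamma}\big)$, so that $N$ fixes the chamber at infinity of $\exp(-\g a^+)o$.

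An element of $\g a$ is called \emph{full} if its component in each simple factor is non-zero. Since all factors have rank at least two, \emph{every hyperplane of $\g a$ contains a full element}. By the Mautner phenomenon~\cite{Zi}, if $H$ is full, then a vector in a unitary representation of $G$ which is fixed by $\exp\R H$ is fixed by $G$.

\subsection{Convexity and parallel subspaces}\label{sub:conv}
We use the following facts about Hadamard manifolds, see~\cite{BGS,BH}.

A convex function which is bounded above along a ray is non-increasing along every ray with the same endpoint. If a complete totally geodesic submanifold $X$ lies at bounded distance from a closed convex set $C$, then this distance is constant, and the nearest point projection maps $X$ isometrically onto a parallel submanifold of $C$. We then say that $X$ is \emph{parallel into} $C$. The union $P(X)$ of all submanifolds of $Y$ parallel to $X$ is convex and splits isometrically as $X\times X^\perp$. Since $Y$ is analytic, $P(X)$ is a complete totally geodesic submanifold.

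\begin{definition}
A \emph{higher rank subspace} is a totally geodesic submanifold $X\subset Y$ isometric to a higher rank space. It is \emph{almost periodic} if the translates $\gamma X$, $\gamma\in\Gamma$, which meet any given compact set form finitely many parallel classes.
\end{definition}

\subsection{The space of totally geodesic immersions}\label{sub:space}
Let $\cF$ be the compact analytic manifold of linear isometric embeddings $x\colon T_o\Sigma\to T_yM$, $y\in M$. Put $f_x=\exp_y\circ\, x\circ\exp_o^{-1}\colon\Sigma\to M$, and let $B$ be the unit ball about $o$. By analyticity, $f_x$ is a totally geodesic isometric immersion if and only if $\int_B|\nabla df_x|^2=0$. These $x$ therefore form the zero set $\cT\subset\cF$ of an analytic function. We identify $x\in\cT$ with $f_x$ and call it, or any of its lifts to $Y$, a \emph{leaf}. For a higher rank subspace $X$, let $\cA(X)\subset\cT$ be the set of leaves having a lift which is parallel into $X$.

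The group $G$ acts on $\cT$ from the right by $f\mapsto f\circ g$. The one-parameter subgroups in $\g k$ and $\g p$ act by restrictions of analytic flows on $\cF$, namely rotations of frames and parallel transport along geodesics.

We regard a tangent vector of $\cF$ at $x$ as a variation field $J$ along $f_x$, and we give $\cF$ the $K$-invariant analytic metric $\|J\|^2=\int_B|J|^2$. Since $\cF$ is compact, $\|J\|$ is uniformly comparable to $|J(o)|+|\nabla J(o)|$.

\begin{lemma}\label{lem:strata}
The set $\cT$ is a finite disjoint union of connected $G$-invariant analytic submanifolds $U_1,\dots,U_m$ of finite volume such that $\overline{U_j}\setminus U_j\subset U_1\cup\dots\cup U_{j-1}$.
\end{lemma}

\begin{proof}
Let $Z\subset\cT$ be a non-empty invariant zero set of analytic functions on $\cF$. Let $Z^0\subset Z$ be the set of points where the differentials of all analytic functions vanishing on $Z$ span a space of the largest dimension. By Whitney's argument~\cite{Wh}, $Z^0$ is an analytic submanifold which is open in $Z$. Its complement in $Z$ is again a zero set, defined by minors. Both sets are invariant under the analytic flows above.

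We start with $Z=\cT$ and repeat the construction with $Z\setminus Z^0$. The process stops, because the ring of analytic functions on $\cF$ is Noetherian~\cite{Fr}. Each $Z^0$ is semianalytic, so it has finite volume and finitely many components~\cite{BM}. We list these components, beginning with those obtained last.
\end{proof}

The $U_j$ are called \emph{strata}. Let $U$ be a stratum, $x\in U$ and $J\in T_xU$. The element $g\in G$ maps $J$ to $J\circ g\in T_{xg}U$. We write $\Jac(x,g)$ for the Jacobian of this map; $\log\Jac$ is bounded when $g$ ranges in a compact set.

Linearizing $\nabla df=0$ gives $\nabla^2_{v,w}J=R(df\,v,J)\,df\,w$. In particular, $J$ is a Jacobi field along every geodesic $c$ of $\Sigma$, and we obtain:
\begin{enumerate}[(J1)]
\item The function $|J|$ is convex on $\Sigma$. If it is constant along $c$, then $J$ is parallel along $c$ and $R(J,\dot c)\dot c=0$.
\item If $|J|$ is bounded along a ray, then $|J|+|\nabla J|$ grows at most linearly along that ray.
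\end{enumerate}

\begin{lemma}\label{lem:cont}
If $U\cap\cA(X)$ has positive volume in a stratum $U$, then $U\subset\cA(X)$.
\end{lemma}

\begin{proof}
Let $\widetilde U$ be a component of the set of lifts to $Y$ of the leaves in $U$. For some $\gamma\in\Gamma$, the leaves parallel into $\gamma X$ have positive volume in $\widetilde U$. They are the zeros of the analytic function $f\mapsto\int_B|\nabla (d(f(\cdot),\gamma X)^2)|^2$, which therefore vanishes on $\widetilde U$.
\end{proof}

\subsection{Geometric superrigidity}
We need the theorem of Mok, Siu and Yeung one factor at a time.

\begin{lemma}\label{lem:msy}
Let $\Lambda$ be a torsion-free cocompact lattice in a connected semisimple Lie group with trivial centre and no compact factors. Write the symmetric space of this group as $X_1\times X_2$, where $X_2$ is the product of the factors of rank one. For every homomorphism $\Lambda\to\Gamma$ there is a smooth equivariant map $\psi\colon X_1\times X_2\to Y$ such that the maps $\psi(\cdot,y)$, $y\in X_2$, are totally geodesic and at bounded distance from each other.
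\end{lemma}

\begin{proof}
Let $\psi$ be an equivariant harmonic map~\cite{ES}. Let $Q$ be a parallel tensor of curvature type on the domain whose restriction to each irreducible factor is orthogonal to the curvature tensor of that factor. The Matsushima formula of~\cite{MSY} states that
\[
\int \mathring Q(\nabla d\psi,\nabla d\psi)=\int\langle Q,\psi^*R\rangle ,
\]
the integrals being taken over the compact quotient. Here a summand $(e_a\wedge e_b)^2$ of $Q$ contributes $|\psi_{ab}|^2-\langle\psi_{aa},\psi_{bb}\rangle$ on the left and $\langle R(\psi_a,\psi_b)\psi_b,\psi_a\rangle$ on the right.

First let $e_a$ and $e_b$ run through orthonormal bases of two different irreducible factors, numbered $i$ and $j$. If $\tau_i$ is the trace of $\nabla d\psi$ over the $i$-th factor, we get $\int\langle\tau_i,\tau_j\rangle\ge\int\sum|\psi_{ab}|^2$. Since $\sum_i\tau_i=0$, all $\tau_i$ and all mixed second derivatives vanish.

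By~\cite{MSY}, an irreducible factor of rank at least two carries a tensor $Q$ as above such that $\mathring Q$ is positive definite on trace-free symmetric tensors and $\langle Q,T\rangle\le0$ for each curvature tensor $T$ of non-positive sectional curvature. Hence $\nabla d\psi$ vanishes on that factor, and $\psi(\cdot,y)$ is totally geodesic. Finally, the derivative of $\psi$ in a direction of $X_2$ is parallel along $X_1$, so it has constant length along $X_1$.
\end{proof}

\section{Convex sets in higher rank spaces}\label{sec:thin}

In this section we show that a random walk on a leaf spends little time near an almost periodic subspace, unless the leaf is parallel into it. For $H\in\g a$, let $|H|_*$ be the least norm of a component of $H$ in a simple factor. Let $m_K$ be the Haar probability measure on $K$.

\begin{lemma}\label{lem:thin}
There is $c>0$ such that for every $d>0$ there is $b>0$ with the following property. If a closed convex set $C\subset\Sigma$ does not contain the ball $B(o,d)$, then
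\[
m_K\{k: k\exp(H)o\in C\}\le b\,e^{-c|H|_*}\qquad\text{for all }H\in\g a^+.
\]
\end{lemma}

\begin{proof}
Let $\delta>0$ be the left-hand side. Below, $b$ denotes constants depending on $\Sigma$ and $d$, while $c,c_0,c_1$ depend only on $\Sigma$. Let $\xi_0$ be the chamber at infinity of $\exp(\g a^+)o$.

Moving the base point by at most $d$ changes the visual measure on chambers by a bounded factor. It moves the point at vector distance $H$ towards a given chamber by at most $d$. So we may assume that $o\notin C$ and that $d(k\exp(H)o,C)\le d$ for all $k\xi_0$ in a set $E$ of chambers of measure at least $\delta/b$. Let $v\in\g p$ be the unit vector pointing to the nearest point of $C$. Then $\langle\exp_o^{-1}p,v\rangle\ge0$ on $C$. As $\exp_o^{-1}$ is $1$-Lipschitz,
\begin{equation}\label{eq:half}
\langle\exp_o^{-1}p,v\rangle\ge-d(p,C)\qquad\text{for all }p\in\Sigma.
\end{equation}

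Fix a minimal gallery from $\g a^+$ to $-\g a^+$, and let $\ker\gamma_1,\dots,\ker\gamma_l$ be the walls it crosses, with $\gamma_j>0$. Put $H_0=H$, and let $H_j$ be the orthogonal projection of $H_{j-1}$ onto $\ker\gamma_j$. The projection of a dominant vector along a simple root is dominant. Hence $H_j$ lies in the $j$-th chamber of the gallery, $\gamma_j(H_{j-1})\ge0$, and $H_l\in-\g a^+$. In an irreducible root system of rank at least two, no non-zero dominant vector is a multiple of a simple root. By compactness, each projection therefore shrinks each component by at most a fixed factor, and so $|H_l|_*\ge c|H|_*$.

The function $k\mapsto\langle\Ad(k)H_l,v\rangle$ has mean zero and $L^2$-norm at least $c|H|_*$, and it lies in a fixed finite-dimensional space. After decreasing $c$, it is therefore at most $-c|H|_*$ on a set $K_0\subset K$ of measure at least $c_0>0$. Choose a compact set $\Omega\subset N$ such that $\Omega\xi_0$ has measure greater than $1-c_0/2$. By Fubini's theorem there is $k\in K_0$ for which $k\Omega\xi_0$ contains half of $E$. We replace $C$ by $k^{-1}C$. Then
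\begin{equation}\label{eq:away}
\langle H_l,v\rangle\le-c|H|_*,
\end{equation}
and there is a set $E_0\subset\Omega$ of Haar measure at least $\delta/b$ with $d(n\exp(H)o,C)\le b$ for $n\in E_0$.

We now find sets $E_j\subset E_{j-1}$ of measure at least $\delta/b$ such that
\begin{equation}\label{eq:ind}
d(n\exp(H_j)o,C)\le b+jc_1\log(1/\delta)\qquad\text{for }n\in E_j.
\end{equation}
Let $u(s)$ be a one-parameter subgroup tangent to $\g g_{-\gamma_j}$. By Fubini's theorem, for at least half of the points $n\in E_{j-1}$ there is $s$ with $nu(s)\in E_{j-1}$ and $\delta/b\le|s|\le b$. Let $E_j$ be the set of these $n$.

The points $\exp(H_{j-1})o$ and $u(s)\exp(H_{j-1})o$ lie in a totally geodesic product $\ker\gamma_j\times\R\mathsf H^2$, and both have first coordinate $H_j$. In the upper half-plane model, with $o=i$, their second coordinates are $it$ and $s+it$, where $t=e^{-\gamma_j(H_{j-1})}\le1$. The segment joining them reaches a height between $|s|/2$ and $b$. So it passes within $b+c_1\log(1/\delta)$ of $\exp(H_j)o$. Since $d(\cdot,C)$ is convex, \eqref{eq:ind} follows.

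As $H_l\in-\g a^+$, the points $n\exp(H_l)o$, $n\in\Omega$, are within $b$ of $\exp(H_l)o$. Now \eqref{eq:half}, \eqref{eq:away} and \eqref{eq:ind} give $c|H|_*\le b+lc_1\log(1/\delta)$.
\end{proof}

On each simple factor of $G$ fix a symmetric, bi-$K$-invariant probability measure with a continuous compactly supported density which is positive near the identity. Let $\mu$ be their product, and let $g_n$ be the right random walk on $G$ with step distribution $\mu$.

\begin{corollary}\label{cor:thin}
With $C$ as in Lemma~\ref{lem:thin} and suitable constants $c$ and $b=b(d)$, we have $\mathbb P(g_no\in C)\le be^{-cn}$ for all $n$.
\end{corollary}

\begin{proof}
We can write $g_no=k\exp(H)o$ with $k$ uniformly distributed and independent of $H\in\g a^+$. Each factor of $G$ is non-amenable and has at most exponential volume growth. Hence, for small $\varepsilon>0$, the probability that $|H|_*\le\varepsilon n$ is exponentially small. Now apply Lemma~\ref{lem:thin}.
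\end{proof}

\begin{proposition}\label{prop:escape}
Let $X$ be an almost periodic higher rank subspace and $m$ a probability measure on $\cT$ with $m(\cA(X))=0$. Then every weak limit $\nu$ of the measures $\frac1n\sum_{k<n}m*\mu^{*k}$ satisfies $\nu(\cA(X))=0$.
\end{proposition}

\begin{proof}
Fix $r>0$. For $R>0$, let $O_R\subset\cT$ be the open set of leaves having a lift that maps the closed ball $\overline B(o,R)$ into the open $r$-neighbourhood of $X$. It suffices to find $\eta(R)$, tending to $0$ as $R\to\infty$, such that
\begin{equation}\label{eq:time}
\limsup_{n\to\infty}\frac1n\sum_{k<n}\mathbb P(xg_k\in O_R)\le\eta(R)\qquad\text{for all }x\notin\cA(X).
\end{equation}
Indeed, then $\nu(O_R)\le\eta(R)$, so $\bigcap_RO_R$ is a null set. As $r\to\infty$, these intersections exhaust $\cA(X)$.

Let $\{X_j\}$ be a maximal family of $\Gamma$-translates of $X$ at mutual Hausdorff distance at least $1$. Since $X$ is almost periodic and $\Gamma$ is cocompact, each closed ball of radius $r+1$ meets at most $n_0$ of them, for some $n_0$. Let $f$ be a lift of $x$ and put $C_j=\{p\in\Sigma:d(f(p),X_j)\le r+1\}$. These sets are closed and convex, and none of them equals $\Sigma$ because $x\notin\cA(X)$. Each point lies in at most $n_0$ of them. If $xg_k\in O_R$, then $B(g_ko,R)\subset C_j$ for some $j$.

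By Corollary~\ref{cor:thin}, the expected total time spent in the finitely many $C_j$ containing $o$ is finite. For any other $j$, let $t_j$ be the time at which the walk first enters $C_j$, and let $s$ bound the length of a step. At time $t_j$ the walk is within $s$ of the complement of $C_j$. Thus $B(g_{t_j+k}o,R)\subset C_j$ requires $k\ge R/s-1$. By the strong Markov property and Corollary~\ref{cor:thin}, the conditional expectation of the number of such $k$ is at most $\sum_{k\ge R/s-1}be^{-ck}$, with $b$ independent of $j$. At most $n_0n$ indices $j$ have $t_j<n$, and \eqref{eq:time} follows.
\end{proof}

\section{Lyapunov exponents and invariant measures}\label{sec:exp}

Let $U$ be a stratum. For a root $\alpha$, let $H_\alpha\in\g a$ be the vector dual to $\alpha$.

\begin{proposition}\label{prop:exp}
For every $AN$-invariant probability measure $\nu$ on $U$ and every simple root $\alpha$,
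\[
\int\log\Jac(x,\exp H_\alpha)\,d\nu(x)\ge0.
\]
\end{proposition}

\begin{proof}
By Mautner's lemma, the $A$-ergodic components of $\nu$ are $N$-invariant, so we may assume that $\nu$ is $A$-ergodic. Oseledets' theorem for $A$ gives a measurable splitting $TU=\bigoplus_\chi V_\chi$, indexed by finitely many linear functionals on $\g a$, such that
\[
\log\|J\circ\exp H\|=\chi(H)+o(|H|)\qquad\text{for }0\neq J\in V_\chi .
\]
We must show that $\sum_\chi\chi(H_\alpha)\dim V_\chi\ge0$. We call this number the \emph{total exponent}, and use the same term for other bundles.

Fix $u\neq e$ in $\exp\g g_{-\alpha}$. It commutes with $\exp(\ker\alpha)$. Hence the bundles
\[
W_\lambda=\bigoplus_{\chi|_{\ker\alpha}=\lambda}V_\chi,\qquad\lambda\in(\ker\alpha)^*,
\]
are invariant under both $A$ and $u$.

Consider a measurable bundle on which $A$ and $u$ act and which has an Oseledets splitting. For a non-zero vector $J$, let $\ell(J)$ be the largest $\chi(H_\alpha)$ among its non-zero components, and put $\ell'(J)=\ell(Ju)$. We call the bundle \emph{balanced} if always $\ell(J)+\ell'(J)\ge0$. The functions $\ell$ and $\ell'$ define two filtrations, and any two filtrations have a common adapted basis. Using such bases, we see that a balanced bundle has non-negative total exponent, and that direct sums and tensor products of balanced bundles are balanced. Equivariant measurable bundle maps respect Oseledets splittings, so a bundle which embeds equivariantly in a balanced one is balanced.

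\smallskip
\emph{Step 1: $W_\lambda$ is balanced for $\lambda\ne0$.} Suppose that $J\in W_\lambda$ has $\ell(J)+\ell'(J)<0$. Choose $Z\in\ker\alpha$ with $\lambda(Z)=1$, and numbers $a<-\ell(J)$ and $a'<-\ell'(J)$ with $a+a'>0$. Then $|J|$ tends to $0$ along both rays
\[
\exp\big(t(H_\alpha+aZ)\big)o\qquad\text{and}\qquad u\exp\big(t(H_\alpha+a'Z)\big)o .
\]
These rays lie in a totally geodesic product $\ker\alpha\times\R\mathsf H^2$. Their projections to $\R\mathsf H^2$ have the same speed and distinct endpoints. So the midpoint of the two points at time $t$ stays at bounded distance from $\exp(\frac t2(a+a')Z)o$. By convexity, $|J|$ is bounded on the segments from $o$ to these midpoints, and hence on the ray $\exp(tZ)o$, $t\geq 0$. By (J2) this contradicts $\lambda(Z)=1$.

\smallskip
\emph{Step 2: the bundle $W_0$.} Choose $Z_0\in\ker\alpha$ on which all other simple roots are positive, and such that $\lambda(Z_0)\ne0$ for every $\lambda\ne0$ that occurs. This element is full. Let $\g n_\alpha$ be the sum of the $\g g_{-\gamma}$ over the positive roots $\gamma$ not proportional to $\alpha$, and let $N_\alpha=\exp\g n_\alpha$. For $n\in N_\alpha$ define
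\[
E_x(n)=\{J\in T_xU: J\text{ is parallel along the line }n\exp(\R Z_0)o\},\qquad E_x=E_x(e).
\]
By (J1), $E_x(n)$ does not change if the line is replaced by a parallel one. So the bundle $E$ is invariant under $A$ and $u$. By (J2), $E\subset W_0$.

If $\chi$ is a non-zero multiple of $\alpha$ and $J\in V_\chi$, then the convex function $H\mapsto|J|(\exp(H)o)$ tends to $0$ along all rays in the half-space $\chi<0$. It is therefore constant along $\ker\alpha$, and so $V_\chi\subset E$. Thus $W_0/E$ has total exponent $0$, and it remains to treat $E$.

The space $E_x(n)$ is the kernel of a quadratic form depending analytically on $n$. So it depends analytically on $n$ outside a proper analytic subset of $N_\alpha$. As $\nu$ is $N_\alpha$-invariant, $e$ lies outside this subset for almost every $x$. Differentiating at $e$, we obtain a measurable bundle map
\[
S\colon E\longrightarrow\g n_\alpha^*\otimes(TU/E).
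\]
It is equivariant under $A$ and $u$, which normalize $N_\alpha$. The vector $Z_0$ has only the exponent $0$ on $W_0$ and only non-zero eigenvalues on $\g n_\alpha^*$. Hence the image of $S$ lies in $\bigoplus_{\lambda\ne0}\g n_\alpha^*\otimes W_\lambda$.

The trivial bundle with fibre $\g n_\alpha^*$ is balanced. Indeed, $\g n_\alpha^*$ is a module over the subalgebra $\g{sl}_2(\R)$ determined by $u$ and $H_\alpha$, and the logarithm of the norm of a vector is a convex function on $\R\mathsf H^2$. By Step~1, $E/\ker S$ is balanced.

\smallskip
\emph{Step 3: the bundle $E'=\ker S$.} As before, for almost every $x$ the space $E'_x(n)\subset E_x(n)$, defined as the kernel of $S$ at $xn$, depends analytically on $n$ near $e$. By the definition of $E'$, its derivative at $e$ is a map $E'\to\g n_\alpha^*\otimes(E/E')$. This map is $A$-equivariant, so it vanishes by the comparison of exponents made above. The same holds at $xn$ for almost all $n$, and therefore $E'_x(n)$ is constant near $e$.

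By analyticity, each $J\in E'_x$ is then parallel along $n\exp(\R Z_0)o$ for all $n\in N_\alpha$. If $\zeta$ is the endpoint of the ray $\exp(tZ_0)o$, then $N_\alpha\zeta$ is dense in $G\zeta$. Thus the smooth convex function $|J|^2$ is non-increasing along every ray ending in $G\zeta$. At any point of $\Sigma$ the directions of these rays have mean zero, and they span the tangent space because $Z_0$ is full. So $|J|$ is constant, $J$ is parallel on $\Sigma$, and all exponents of $E'$ vanish.

The total exponent of $TU$ is the sum of those of the $W_\lambda$ with $\lambda\neq0$, of $W_0/E$, of $E/E'$ and of $E'$. Each of these is non-negative.
\end{proof}

\begin{proposition}\label{prop:inv}
Suppose that $\overline U\setminus U\subset\cA(X_1)\cup\dots\cup\cA(X_q)$, where the $X_i$ are almost periodic, and that each $U\cap\cA(X_i)$ has volume zero. Then $U$ carries an absolutely continuous $G$-invariant probability measure.
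\end{proposition}

\begin{proof}
Let $m$ be the normalized volume of $U$. If the assertion fails, the unitary representation $(\kappa(g)\phi)(x)=\phi(xg)\Jac(x,g)^{1/2}$ on $L^2(U,m)$ has no invariant vectors. By property~(T), $\vartheta=\|\kappa(\mu)\|<1$. Jensen's inequality gives
\[
\iint\log\Jac\,dm\,d\mu^{*n}\le2\log\langle\kappa(\mu)^n1,1\rangle\le2n\log\vartheta .
\]
By the chain rule, the left-hand side equals $n\iint\log\Jac\,dm_n\,d\mu$, where $m_n=\frac1n\sum_{k<n}m*\mu^{*k}$. Let $\nu$ be a weak limit of the $m_n$ on $\overline U$. It is $\mu$-stationary, and $\nu(U)=1$ by Proposition~\ref{prop:escape}. The function $\log\Jac$ is bounded and continuous on $U\times\operatorname{supp}\mu$, so
\begin{equation}\label{eq:neg}
\iint\log\Jac\,d\nu\,d\mu\le2\log\vartheta<0.
\end{equation}

By Furstenberg's description of stationary measures~\cite{Fu,NZ}, $\nu=\nu_0*m_K$ for an $AN$-invariant probability measure $\nu_0$. The map $s\mapsto\int\log\Jac(x,s)\,d\nu_0$ is a homomorphism $AN\to\R$. It thus has the form $n\exp H\mapsto\chi(H)$ with $\chi$ linear. Write $g\in N\exp(H(g))K$. Since $K$ acts isometrically on $U$, the left-hand side of \eqref{eq:neg} equals $\chi(\bar H)$, where $\bar H=\int H(g)\,d\mu(g)$.

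For $H'\in\g a^+$, the function $go\mapsto\langle H',H(g)\rangle$ is a non-negative multiple of a Busemann function. It is convex, so its mean over any $K$-orbit is at least its value $0$ at $o$. Hence $\langle H',\bar H\rangle\ge0$ for all $H'\in\g a^+$, that is, $\bar H$ is a non-negative combination of the $H_\alpha$ with $\alpha$ simple. Proposition~\ref{prop:exp} yields $\chi(\bar H)\ge0$, contradicting \eqref{eq:neg}.
\end{proof}

\section{Homogeneous families of totally geodesic submanifolds}\label{sec:hom}

\begin{definition}
A \emph{homogeneous family} consists of a simply connected Lie group $L$, a lattice $\Lambda\subset L$, a homomorphism $\g g\to\g l$ such that the corresponding subgroup acts ergodically on $\Lambda\backslash L$, and a continuous map $\Phi\colon\Lambda\backslash L\to\cT$ with $\Phi(h\exp\xi)=\Phi(h)\exp\xi$ for all $\xi\in\g g$.
\end{definition}

The aim of this section is the following result. We assume its hypothesis until the end of the section.

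\begin{proposition}\label{prop:hom}
Let $U$ be a stratum with an absolutely continuous $G$-invariant probability measure. Then there are a homogeneous family $\Phi$ and a non-empty open subset of $U$ each of whose leaves has a lift parallel to a lift of a leaf of $\Phi$.
\end{proposition}

We first show that $G$ acts on each tangent space of $U$.

\begin{lemma}\label{lem:rho}
There is a non-empty connected invariant open set $U'\subset U$ such that for each $x\in U'$ there is a unique representation $\rho_x$ of $G$ on $T_xU$ with
\begin{equation}\label{eq:rho}
|\rho_x(g)J|(gp)=|J|(p)\qquad\text{for all }g\in G,\ p\in\Sigma,\ J\in T_xU.
\end{equation}
It depends analytically on $x$.
\end{lemma}

\begin{proof}
We use Zimmer's cocycle superrigidity in the form of \cite[Theorem~1.4]{FM}. It states that a bounded linear cocycle over an ergodic probability measure preserving action of $G$ is measurably cohomologous to the product of a representation $\pi$ of $G$ and a cocycle with values in a compact group commuting with $\pi(G)$.

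Apply this to the derivative cocycle on an ergodic component, and pass to the extension by the compact group. We obtain a probability measure preserving $G$-space of points $\omega$ over $U$, a $G$-module $(V,\pi)$, and measurable isomorphisms $e_\omega\colon V\to T_xU$ with
\[
e_{\omega g}(v)=e_\omega(\pi(g)v)\circ g .
\]
We claim that $\phi_\omega(v,w)=\langle e_\omega v,e_\omega w\rangle(o)$ is a $G$-invariant function of $\omega$.

Let $v$ and $w$ have $\g a$-weights $\chi$ and $\chi'$. Choose a full element $H\in\ker\chi$ and put $c(t)=\exp(tH)o$. The function $|e_\omega v|^2(c(t))=\phi_{\omega\exp tH}(v,v)$ is convex in $t$, hence constant by Poincar\'e recurrence. By (J1) and the Jacobi equation, the function
\[
\langle e_\omega v,e_\omega w\rangle(c(t))=e^{-t\chi'(H)}\phi_{\omega\exp tH}(v,w)
\]
is affine in $t$. By recurrence again, it vanishes if $\chi'(H)\ne0$ and is constant if $\chi'(H)=0$. In both cases $\phi(v,w)$ is invariant under $\exp\R H$, and hence under $G$. This proves the claim. The claim says that $e_\omega\pi e_\omega^{-1}$ satisfies \eqref{eq:rho}. So a representation $\rho_x$ exists for $x$ in a set of positive volume.

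The infinitesimal form of \eqref{eq:rho} is a linear equation for the endomorphism $T=\rho_x(\xi)$, $\xi\in\g g$:
\begin{equation}\label{eq:lin}
\langle TJ,J'\rangle+\langle J,TJ'\rangle=-\xi\cdot\langle J,J'\rangle\quad\text{on }\Sigma,\qquad J,J'\in T_xU .
\end{equation}
The solutions of the homogeneous equation form the Lie algebra $\g c_x$ of the compact group of linear maps preserving all functions $|J|$. A representation satisfying \eqref{eq:rho} normalizes this group. It centralizes $\g c_x$, since $G$ has no non-trivial homomorphism to a compact Lie group. As $\g g=[\g g,\g g]$, the operator $\rho_x(\xi)$ is orthogonal to $\g c_x$ for the trace form, which is definite on $\g c_x$. This proves uniqueness.

The set where $\dim\g c_x$ is minimal is open, invariant and of full volume. On it, \eqref{eq:lin} has a unique least squares solution in $L^2(B)$ which is orthogonal to $\g c_x$, and this solution is analytic in $x$. On a subset of positive volume of some component $U'$, it is an exact solution and defines a representation of $\g g$. By analyticity the same is true on all of $U'$.
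\end{proof}

\begin{lemma}\label{lem:frame}
There are a principal bundle $\cP\to U'$ with compact structure group, a lift of the $G$-action to $\cP$ preserving a finite smooth volume, a $G$-module $\g w$, and a trivialization $w\mapsto\widehat w$ of $T\cP$ by $\g w$ with the following properties. Here $p\exp(tw)$ denotes the local flow of $\widehat w$.
\begin{enumerate}[i)]
\item $p\exp(tw)g=pg\exp(t\,g^{-1}w)$ whenever either side is defined.
\item The norm of the projection of $\widehat w$ to $TU$ is a $G$-invariant function on $\cP$.
\item If $G$ fixes $w$, then the flow lines of $\widehat w$ project to curves of mutually parallel leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $I_g\colon T_xU\to T_{xg}U$ by $I_gJ=(\rho_x(g)J)\circ g$. By \eqref{eq:rho}, $|I_gJ|=|J|$ as functions on $\Sigma$. So $I_g$ is an isometry and, by uniqueness, it intertwines $\rho_x$ and $\rho_{xg}$. It follows that the maps $I_g$ define a right action of $G$. Since $\det\rho_x=1$, the group $G$ preserves the finite volume of $U'$.

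All $\rho_x$ are isomorphic to one module $(V,\pi)$. Choose an inner product on $V$ for which $\pi(\g k)$ is skew-symmetric and $\pi(\g p)$ is symmetric. Then the commutant $\End_G(V)$ is closed under adjoints. The orthogonal projection $\mathrm{pr}\colon\End(V)\to\End_G(V)$ is a bimodule map and preserves positive definiteness. Let $\cP$ be the set of intertwining isomorphisms $e\colon V\to T_xU$ with $\mathrm{pr}(e^*e)=1$. This is a principal bundle whose group $D$ consists of the orthogonal elements of $\End_G(V)$.

The group $G$ acts on $\cP$ by $e\mapsto I_g\circ e$. This action commutes with $D$, preserves $e^*e$, and multiplies the tautological $V$-valued form by $\pi(g)^{-1}$. The volume of $U'$ and the Haar measure of $D$ give a finite invariant volume.

Changing a connection on $\cP$ changes its torsion by an element in the image of the natural map $V^*\otimes\g d\to\Lambda^2V^*\otimes V$. This map is injective because $\g d\subset\g{so}(V)$. Fix a $(G\times D)$-invariant complement of its image. There is a unique connection with torsion in this complement, and by uniqueness it is $G$-invariant.

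Together with the tautological form, this connection trivializes $T\cP$ by $\g w=V\oplus\g d$, where $G$ acts trivially on $\g d$. Properties i) and ii) are now clear. If $v\in V$ is fixed by $G$, then $|e(v)|$ is constant on $\Sigma$ by \eqref{eq:rho}, which gives iii).
\end{proof}

Write $\g w=\g w_0\oplus\g w_1$, where $\g w_0$ is the space of fixed vectors and $\g w_1$ is its invariant complement. We call a connected invariant submanifold $\cN\subset\cP$ \emph{admissible} if it has a finite smooth invariant volume and $T\cN=\{\widehat w:w\in\g l\}$ for a fixed submodule $\g l\supset\g w_1$. The components of $\cP$ are admissible. We fix an admissible $\cN$ of the least dimension.

\begin{lemma}\label{lem:const}
Every smooth equivariant map from an invariant open subset of $\cN$ to a finite-dimensional $G$-module is locally constant.
\end{lemma}

\begin{proof}
Let $F$ be such a map. For $\xi\in\g p$, Poincar\'e recurrence under $\exp\R\xi$ shows that $F$ has no components in the non-zero eigenspaces of $\xi$. So $F$ takes values in the fixed vectors, and its components are invariant functions. In particular, if $u$ is a smooth invariant function, then $du$ is an equivariant map to $\g l^*$. Hence all $\widehat wu$ are invariant, and $\widehat wu=0$ for $w\in\g w_1$.

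Choose smooth invariant functions $u_1,\dots,u_k$ with independent differentials on a non-empty invariant open set, with $k$ as large as possible. By maximality, the invariant functions $\widehat wu_i$ are locally constant on the common level sets of the $u_i$. So each component of a level set is tangent to a fixed submodule containing $\g w_1$. By the coarea formula, almost all level sets have a finite smooth invariant volume. Their components are then admissible, and the minimality of $\cN$ forces $k=0$.
\end{proof}

We apply Lemma~\ref{lem:const} to the structure functions of the fields $\widehat w$, to the generators of the $G$-action, to the density of the volume, and to the functions in Lemma~\ref{lem:frame}~ii). It follows that $\g l$ is a Lie algebra acting locally simply transitively on $\cN$, and that $G$ acts through a homomorphism $\g g\to\g l$. The volume is a constant multiple of the one defined by the fields $\widehat w$. These fields have constant divergence and project to vectors of constant length in $TU$.

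The fields $\widehat w$ need not be complete. The rest of the section overcomes this difficulty.

\begin{lemma}\label{lem:erg}
The action of $G$ on $\cN$ is ergodic.
\end{lemma}

\begin{proof}
Let $u$ be a bounded measurable invariant function. Let $w$ be an eigenvector of some $\xi\in\g p$ with positive eigenvalue. By Lemma~\ref{lem:frame}~i) and recurrence under $\exp\R\xi$, the flow line of $\widehat w$ through almost every point is complete. The flow preserves the volume, since the divergence is constant and the volume is finite. By Mautner's lemma, $u$ is invariant under this flow. Such vectors $w$ span $\g w_1$, so $\widehat wu=0$ in the sense of distributions for all $w\in\g w_1$.

The space $\g l_0=\g l\cap\g w_0$ is a subalgebra whose local action commutes with $G$. For a smooth function $\varphi$ supported in a small closed ball of $\g l_0$, put
\[
u_\varphi(p)=\int u(p\exp w)\varphi(w)\,dw .
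\]
This is a bounded invariant function on the invariant open set where $p\exp w$ is defined for all $w$ in the ball. By the first paragraph, its derivatives along $\g w_1$ vanish. Its derivatives along $\g l_0$ are again of the form $u_{\varphi'}$. So all its distributional derivatives are bounded, and it is smooth. By Lemma~\ref{lem:const} it is locally constant. Letting $\varphi$ run through an approximate identity, we see that $u$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hom}]
Let $w_1,\dots,w_n$ be a basis of $\g l$ consisting of $\g a$-weight vectors, with weights $\chi_1,\dots,\chi_n$. For small $\varepsilon>0$ there is a non-empty open set of points $p\in\cN$ for which
\begin{equation}\label{eq:rect}
p\exp(sw_i)\exp(tw_j)\quad\text{is defined for all }|s|,|t|\le\varepsilon\text{ and all }i,j.
\end{equation}
We claim that \eqref{eq:rect} holds for almost every $p$. Given $i$ and $j$, the cone $\{\chi_i\ge0,\ \chi_j\ge0\}$ has interior points or is a hyperplane. In either case it contains a full element $H$. The flow $\exp tH$ is ergodic by Lemma~\ref{lem:erg}, so almost every orbit enters the open set above at a positive time. Now Lemma~\ref{lem:frame}~i) proves the claim. In particular, the flow $T^j_t$ of $\widehat w_j$ is complete almost everywhere, and it preserves the volume.

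Let $\cB$ be the algebra of smooth functions on $\cN$ all of whose iterated derivatives along $\g l$, including the function itself, are bounded. For $u\in\cB$ and $|t|\le\varepsilon$, the function $u\circ T_t^j$ is smooth on an open set of full measure. On that set,
\begin{equation}\label{eq:comm}
\widehat w\,(u\circ T^j_t)=\big(\widehat{w'}u\big)\circ T^j_t,\qquad w'=e^{-t\ad w_j}w.
\end{equation}
By \eqref{eq:rect}, almost every segment of a flow line of $\widehat w_i$ lies entirely in that open set. So \eqref{eq:comm} also holds in the sense of distributions on $\cN$. By induction, all distributional derivatives of $u\circ T^j_t$ are bounded, and it agrees almost everywhere with an element of $\cB$. Thus each $T^j$ defines a smooth one-parameter group of automorphisms of $\cB$, with generator $\widehat w_j$, satisfying \eqref{eq:comm}.

Let $L$ be the simply connected group with Lie algebra $\g l$. Consider a product $R(s)$ of these automorphisms whose times depend smoothly on $s$, and let $h(s)\in L$ be the corresponding product of exponentials. By \eqref{eq:comm}, $R^{-1}\dot R$ is the derivation given by $h^{-1}\dot h\in\g l$. In particular, $R$ is constant if $h$ is. So canonical coordinates of the second kind define a local action of $L$ on $\cB$, and this extends to an action of $L$.

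Consequently $L$ acts from the right on the set of characters of $\cB$. The points of $\cN$ give distinct characters, because $C_c^\infty(\cN)\subset\cB$. Near the identity, the action on such a character is the given local action. Since $\cN$ is connected, it is an open subset of a single orbit $\Lambda\backslash L$, with $\Lambda$ discrete. This subset is invariant up to null sets under each $\exp\R w_j$, hence under $L$, and so it has full measure. Therefore $\Lambda$ is a lattice, and the action of $G$ is ergodic by Lemma~\ref{lem:erg}.

Embed $\cF$ in a Euclidean space. The projection $\cN\to\cT$ has bounded derivatives along the $\widehat w_j$, and almost every flow line of $\widehat w_j$ in $\Lambda\backslash L$ lies in $\cN$. So its weak derivatives on $\Lambda\backslash L$ are bounded, and it extends to a Lipschitz map $\Phi\colon\Lambda\backslash L\to\cT$. By continuity, $\Phi$ is a homogeneous family.

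Finally, $\g l+\g w_0=\g w$. So the points $p\exp w$, with $p\in\cN$ and small $w\in\g w_0$, cover an open subset of $\cP$. By Lemma~\ref{lem:frame}~iii), its projection to $U$ has the required property.
\end{proof}

\section{From homogeneous families to symmetric subspaces}\label{sec:sym}

\begin{proposition}\label{prop:sym}
For every homogeneous family $\Phi$ there is an almost periodic higher rank subspace $X$ with $\Phi(\Lambda\backslash L)\subset\cA(X)$.
\end{proposition}

\begin{proof}
Since $L$ is simply connected, $\Phi$ lifts to a continuous family of leaves $f_h\colon\Sigma\to Y$, $h\in L$. It satisfies $f_{\lambda h}=\sigma(\lambda)f_h$ for a homomorphism $\sigma\colon\Lambda\to\Gamma$. We may replace $\Lambda$ by subgroups of finite index, provided that we use ergodicity only for the original lattice.

\smallskip
\emph{Step 1: the amenable radical.} Let $\bar L$ be the quotient of $L$ by its largest closed normal amenable subgroup. It is semisimple, with trivial centre and no compact factors. The group $\Lambda$ is finitely generated, its image $\bar\Lambda$ is a lattice in $\bar L$, and the kernel $\Delta$ of $\Lambda\to\bar\Lambda$ is amenable, see \cite{GeS}, in particular Lemma~2.1 there.

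Amenable subgroups of $\Gamma$ are finitely generated and virtually abelian~\cite{An,BuS}. So $\sigma(\Delta)$ has a characteristic subgroup $\Pi\cong\Z^k$ of finite index, which is normalized by $\sigma(\Lambda)$. By the flat torus theorem \cite[Theorem~II.7.1]{BH}, the minimal set of $\Pi$ splits as $\Min(\Pi)=Y'\times\R^k$, and $\Pi$ acts by translations of $\R^k$. The group $\sigma(\Lambda)$ preserves this set and its splitting. After passing to finite index, $\sigma(\Lambda)=\Pi\times\Gamma'$.

Let $\sigma'\colon\Lambda\to\Gamma'$ be the second component of $\sigma$. The group $\sigma'(\Delta)$ is finite, hence trivial because $\Gamma$ is torsion-free. So $\sigma'$ factors through $\bar\Lambda$.

\smallskip
\emph{Step 2: non-uniform factors.} After passing to finite index again, $\bar\Lambda$ is a product of torsion-free irreducible lattices $\Lambda_i\subset L_i$, where $\bar L=\prod L_i$. The original lattice has discrete image in each $L_i$. By ergodicity, $\g g$ has non-zero image in each $\g l_i$, so $L_i$ has real rank at least two.

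If $\Lambda_i$ is not cocompact, then it contains an element of infinite order generating a distorted cyclic subgroup~\cite{LMR}. Cyclic subgroups of $\Gamma$ are undistorted, so $\sigma'$ kills this element. By the normal subgroup theorem~\cite{Ma}, $\sigma'(\Lambda_i)$ is finite, hence trivial. Thus $\sigma'$ factors through the product of the cocompact $\Lambda_i$.

\smallskip
\emph{Step 3: the subspace.} Apply Lemma~\ref{lem:msy} to this product. We obtain a $\sigma'$-equivariant map $\psi\colon X_1\times X_2\to Y$. The images $X_y=\psi(X_1\times\{y\})$ are mutually parallel, and they are higher rank subspaces or points.

The function $d(\psi(\cdot),\Min(\Pi))$ is invariant under a cocompact group, so it is bounded. Hence $X_y$ is parallel to its projection $X'_y\subset\Min(\Pi)$. This projection has no flat factor, so it lies in a slice $Y'\times\{\mathrm{pt}\}$. Let $C_y\cong X'_y\times\R^k$ be the convex set obtained from $X'_y$ by all translations of $\R^k$. It depends continuously on $y$, and $\sigma(\lambda)C_y=C_{\lambda y}$.

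Fix a point of $X_2$ and let $y(h)$ be its image under $h\in L$. The algebra $\g g$ maps trivially to every simple factor of rank one. So $y(h\exp\xi)=y(h)$ for $\xi\in\g g$. The function
\[
h\longmapsto d\big(f_h(o),C_{y(h)}\big)
\]
is continuous on $\Lambda\backslash L$ and convex along the orbits of $\exp\R\xi$, $\xi\in\g p$. By recurrence and continuity, it is constant along all these orbits. So $f_h(\Sigma)$ is parallel into $C_{y(h)}$. As $\Sigma$ has no flat factor, $f_h(\Sigma)$ is in fact parallel into $X'_{y(h)}$. Hence it is parallel into $X=X_{y_0}$, for any fixed $y_0$. In particular, $X$ is not a point.

It remains to see that $X$ is almost periodic. There is a compact set $\Omega\subset Y$ with $X\subset\sigma'(\Lambda)\Omega$. If $\gamma X$ meets a given compact set, then for some $\lambda\in\Lambda$ the element $\gamma\sigma'(\lambda)$ belongs to a finite subset of $\Gamma$ depending only on that set. Since $\sigma'(\lambda)X$ is parallel to $X$, the translates $\gamma X$ in question form finitely many parallel classes.
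\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{theorem}\label{th:strata}
For every stratum $U$ there is an almost periodic higher rank subspace $X$ with $U\subset\cA(X)$.
\end{theorem}

\begin{proof}
We argue by induction along the ordering of Lemma~\ref{lem:strata}. Let $U=U_j$, and suppose that $U_i\subset\cA(X_i)$ for $i<j$, with $X_i$ almost periodic. If some $U\cap\cA(X_i)$ has positive volume, we are done by Lemma~\ref{lem:cont}. Otherwise Proposition~\ref{prop:inv} provides an absolutely continuous invariant probability measure on $U$. By Propositions~\ref{prop:hom} and~\ref{prop:sym}, a non-empty open subset of $U$ lies in $\cA(X)$ for some almost periodic $X$. We conclude by Lemma~\ref{lem:cont}.
\end{proof}

\begin{lemma}\label{lem:closed}
Let $X\subset Y$ be a totally geodesic copy of $\Sigma$ such that $\cA(X)$ is a union of strata. Then the stabilizer $\Gamma_X$ of the parallel class of $X$ acts cocompactly on $P(X)$. Moreover, $X$ lies in a lift of a closed totally geodesic locally symmetric submanifold of $M$.
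\end{lemma}

\begin{proof}
The leaves in $Y$ with image parallel to $X$ form a manifold $\Theta\cong\Isom(X)\times X^\perp$. The natural map $\Gamma_X\backslash\Theta\to\cF$ is an injective immersion with image $\cA(X)$. This image is a finite union of strata, each of finite volume and of dimension at most $\dim\Theta$. So $\Gamma_X\backslash\Theta$ has finite volume for any metric induced from $\cF$.

For the Sasaki metric, $\Theta\to P(X)$ is a Riemannian submersion with compact, mutually isometric fibres. Thus $\Gamma_X\backslash P(X)$ has finite volume. It is complete and non-positively curved, and its injectivity radius is at least that of $M$. Therefore it is compact.

By Eberlein's theorem~\cite{Eb1}, the de Rham decomposition of a Hadamard manifold with a compact quotient has the form $\R^k\times X_s\times Y_0$, where $X_s$ is symmetric of non-compact type and $\Isom(Y_0)$ is discrete. We apply this to $P(X)=X\times X^\perp$. Then $X$ lies in a slice $\R^k\times X_s\times\{y\}$. The $\Gamma_X$-translates of this slice form a locally finite family, so its stabilizer acts cocompactly on it.
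\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
By Theorem~\ref{th:strata}, there are finitely many higher rank subspaces such that every copy of $\Sigma$ is parallel into a translate of one of them. We may enlarge each of them to a subspace $X$ which is not parallel into any higher rank subspace of larger dimension. It suffices to show that such an $X$ lies in a lift of a closed totally geodesic locally symmetric submanifold.

For this we apply Theorem~\ref{th:strata} with $X$ in place of $\Sigma$. Let $U$ be a stratum meeting $\cA(X)$, and let $U\subset\cA(X')$. Then $X$ is parallel into a translate of $X'$. By the choice of $X$, it is parallel to that translate, so $U\subset\cA(X)$. Hence $\cA(X)$ is a union of strata, and Lemma~\ref{lem:closed} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Assume i), and rescale $\Sigma$ so that the submanifold is locally isometric to it. For a suitable $x\in\cF$ the analytic map $f_x$ is totally geodesic near $o$, hence everywhere. So ii) follows from Theorem~\ref{th:A}.

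Assume ii), and let $\R^k\times X$ be the universal cover of the submanifold, with $X$ of non-compact type. Its fundamental group injects into $\pi_1(M)$. By~\cite{Eb2}, it has a subgroup of finite index isomorphic to $\Z^k\times\Lambda$, where $\Lambda$ is a cocompact lattice in $\Isom^0(X)$. The copy of $\Sigma$ lies in a slice $\{\mathrm{pt}\}\times X$, so the isometry algebra of $X$ contains $\g g$. This gives iii).

Assume iii), and apply Lemma~\ref{lem:msy} to the inclusion of the lattice in $\Gamma$. The map $\psi$ is proper, so its totally geodesic restriction to each irreducible factor of $X_1$ is a homothetic embedding. The simple algebra $\g g$ embeds in the isometry algebra of one of these factors. By the theorem of Karpelevich and Mostow~\cite{Ka,Mo}, that factor contains a totally geodesic submanifold homothetic to $\Sigma$. This gives i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
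By Theorem~\ref{th:A}, a lift of the immersion lies at a constant distance $r\geq 0$ from a lift $\widetilde M_i$ of some $M_i$. The set $\{y\in Y:d(y,\widetilde M_i)=r\}$ projects to a compact subset of $M$, which must be all of $M$. This subset has measure zero unless $\widetilde M_i=Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $X$ be a higher rank subspace containing a copy of $\Sigma$. The projection of this copy to an irreducible factor of $X$ is either constant or a homothetic embedding. By the bound on $\dim M$, exactly one factor of $X$ admits such an embedding, and that factor is homothetic to $\Sigma$. So all copies of $\Sigma$ in $X$ are parallel. By Theorem~\ref{th:strata}, each stratum lies in a single parallel class modulo $\Gamma$. Thus there are finitely many classes, each is a union of strata, and Lemma~\ref{lem:closed} applies.

Now let $\Sigma=\mathsf F_4^4/\mathsf{Sp}_3\mathsf{Sp}_1$, which has dimension $28$ and rank $4$. A classical symmetric space containing $\Sigma$ has rank at least $4$, and the standard complex representation of its group has dimension at least $26$. Such a space has dimension at least $88$. The only exceptional space of rank at least $4$ and of dimension between $29$ and $40$ is $\mathsf E_6^2/\mathsf{SU}_6\mathsf{Sp}_1$. It has dimension $40$ and contains $\Sigma$ by~\cite{KR}. So $m(\Sigma)=40$.

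If $\dim M=40$ and there are infinitely many classes, then one of the subspaces $X$ given by Theorem~\ref{th:strata} contains two copies of $\Sigma$ which are not parallel. By the first paragraph, $X$ must be homothetic to $\mathsf E_6^2/\mathsf{SU}_6\mathsf{Sp}_1$, and so $X=Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} M.~T. Anderson, On the fundamental group of nonpositively curved manifolds, \emph{Math. Ann.} \textbf{276} (1987).

\bibitem{Ba} W. Ballmann, Nonpositively curved manifolds of higher rank, \emph{Ann. of Math.} \textbf{122} (1985).

\bibitem{BGS} W. Ballmann, M. Gromov, V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem{BS} V. Bangert, V. Schroeder, Existence of flat tori in analytic manifolds of nonpositive curvature, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{24} (1991), 605--634.

\bibitem{BO} J. Berndt, C. Olmos, The index conjecture for symmetric spaces, \emph{J. Reine Angew. Math.} \textbf{772} (2021).

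\bibitem{BM} E. Bierstone, P. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} \textbf{67} (1988).

\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BRW} A. Brown, F. Rodriguez Hertz, Z. Wang, Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds, \emph{Ann. of Math.} \textbf{196} (2022).

\bibitem{BuS} M. Burger, V. Schroeder, Amenable groups and stabilizers of measures on the boundary of a Hadamard manifold, \emph{Math. Ann.} \textbf{276} (1987).

\bibitem{BSp} K. Burns, R. Spatzier, Manifolds of nonpositive curvature and their buildings, \emph{Publ. Math. IH\'ES} \textbf{65} (1987).

\bibitem{CN} B.-Y. Chen, T. Nagano, Totally geodesic submanifolds of symmetric spaces II, \emph{Duke Math. J.} \textbf{45} (1978).

\bibitem{Eb1} P. Eberlein, Isometry groups of simply connected manifolds of nonpositive curvature II, \emph{Acta Math.} \textbf{149} (1982).

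\bibitem{Eb2} P. Eberlein, Euclidean de Rham factor of a lattice of nonpositive curvature, \emph{J. Differential Geom.} \textbf{18} (1983).

\bibitem{ES} J. Eells, J.~H. Sampson, Harmonic mappings of Riemannian manifolds, \emph{Amer. J. Math.} \textbf{86} (1964).

\bibitem{EM} A. Eskin, G. Margulis, Recurrence properties of random walks on finite volume homogeneous manifolds, in \emph{Random walks and geometry}, de Gruyter, 2004.

\bibitem{FFL} S. Filip, D. Fisher, B. Lowe, Finiteness of totally geodesic hypersurfaces, arXiv:2408.03430.

\bibitem{FM} D. Fisher, G. Margulis, Local rigidity for cocycles, in \emph{Surveys in Differential Geometry VIII}, International Press, 2003.

\bibitem{Fr} J. Frisch, Points de platitude d'un morphisme d'espaces analytiques complexes, \emph{Invent. Math.} \textbf{4} (1967).

\bibitem{Fu} H. Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} \textbf{108} (1963).

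\bibitem{GeS} T. Gelander, R. Slutsky, On the minimal size of a generating set of lattices in Lie groups, \emph{J. Lie Theory} \textbf{30} (2020); arXiv:1903.04828.

\bibitem{GoS} E. Goetze, R. Spatzier, Smooth classification of Cartan actions of higher rank semisimple Lie groups and their lattices, \emph{Ann. of Math.} \textbf{150} (1999).

\bibitem{Ka} F.~I. Karpelevich, Surfaces of transitivity of a semisimple subgroup of the group of motions of a symmetric space, \emph{Dokl. Akad. Nauk SSSR} \textbf{93} (1953).

\bibitem{Kl} S. Klein, Totally geodesic submanifolds in Riemannian symmetric spaces, in \emph{Differential Geometry}, World Scientific, 2009; arXiv:0810.4413.

\bibitem{KL} B. Kleiner, B. Leeb, Rigidity of invariant convex sets in symmetric spaces, \emph{Invent. Math.} \textbf{163} (2006).

\bibitem{KR} A. Kollross, A. Rodr\'iguez-V\'azquez, Totally geodesic submanifolds in exceptional symmetric spaces, \emph{Adv. Math.} \textbf{418} (2023); arXiv:2202.10775.

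\bibitem{LMR} A. Lubotzky, S. Mozes, M.~S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, \emph{Publ. Math. IH\'ES} \textbf{91} (2000).

\bibitem{Ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MSY} N. Mok, Y.-T. Siu, S.-K. Yeung, Geometric superrigidity, \emph{Invent. Math.} \textbf{113} (1993).

\bibitem{Mo} G.~D. Mostow, Some new decomposition theorems for semi-simple groups, \emph{Mem. Amer. Math. Soc.} \textbf{14} (1955).

\bibitem{MW} T. Murphy, F. Wilhelm, Random manifolds have no totally geodesic submanifolds, \emph{Michigan Math. J.} \textbf{68} (2019).

\bibitem{NZ} A. Nevo, R. Zimmer, Homogenous projective factors for actions of semi-simple Lie groups, \emph{Invent. Math.} \textbf{138} (1999).

\bibitem{Qu} J.-F. Quint, Groupes convexes cocompacts en rang sup\'erieur, \emph{Geom. Dedicata} \textbf{113} (2005).

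\bibitem{Ra} M. Ratner, Raghunathan's topological conjecture and distributions of unipotent flows, \emph{Duke Math. J.} \textbf{63} (1991).

\bibitem{Sc} V. Schroeder, Structure of flat subspaces in low dimensional manifolds of nonpositive curvature, \emph{Manuscripta Math.} \textbf{64} (1989).

\bibitem{Wh} H. Whitney, Elementary structure of real algebraic varieties, \emph{Ann. of Math.} \textbf{66} (1957).

\bibitem{Wo} J.~A. Wolf, Elliptic spaces in Grassmann manifolds, \emph{Illinois J. Math.} \textbf{7} (1963).

\bibitem{Zi} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
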